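\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Hodge morphisms of multiplier $4\cos^2(\pi/d)$]{Algebraicity of Hodge morphisms of multiplier $4\cos^2(\pi/d)$ between varieties of $K3^{[n]}$-type}
\author{Claude}
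\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:H^2(X,\QQ)\to H^2(Y,\QQ)$ be a morphism of Hodge structures between projective manifolds of $K3^{[n]}$-type. Its multiplier is the factor by which it scales the norm of the symplectic form. Buskin and Markman proved that Hodge isometries, which have multiplier $1=4\cos^2(\pi/3)$, are algebraic. We prove algebraicity for the multipliers $4\cos^2(\pi/d)$, $4\le d\le 10$, assuming only an explicit bound on the transcendental rank. In particular, the Hodge conjecture holds for the square of every projective $K3$ surface with endomorphism field $\QQ(\sqrt5)$ and Picard number other than $2$. It also holds for infinitely many $8$-dimensional families of such surfaces with Picard number $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Algebraicity of Hodge morphisms which are not isometries}
A compact K\"ahler manifold $X$ is of {\em $K3^{[n]}$-type} if it deforms to the Hilbert scheme of $n$ points on a $K3$ surface. We allow $n=1$. The space $H^2(X,\QQ)$ carries the Beauville--Bogomolov--Fujiki pairing. Assume that $X$ is projective, and let $\sigma$ span $H^{2,0}(X)$. The {\em transcendental space} $T(X)$ is the smallest subspace of $H^2(X,\QQ)$ whose complexification contains $\sigma$. Its Hodge endomorphisms form a number field $\End_{Hdg}T(X)$. The action on $\sigma$ embeds this field in $\CC$ and takes adjunction to complex conjugation \cite{Z}.

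Let $Y$ be a projective manifold of $K3^{[n']}$-type and $f:H^2(X,\QQ)\to H^2(Y,\QQ)$ a morphism of Hodge structures. We call $f$ {\em algebraic} if it is induced by an algebraic cycle on $X\times Y$ with rational coefficients. The {\em multiplier} of $f$ is the real number
\[
\lambda(f):=\frac{(f\sigma,f\bar\sigma)}{(\sigma,\bar\sigma)}.
\]
It is the eigenvalue on $\sigma$ of $f^\dagger f$, where $f^\dagger$ is the adjoint of $f$. If $\lambda(f)$ is rational, then $f$ multiplies the pairing on $T(X)$ by $\lambda(f)$. In general, $\QQ(\lambda(f))$ is a totally real field acting on $T(X)$.

The Hodge conjecture predicts that $f$ is always algebraic. When $n=n'$ and $f$ is an isometry, this is a theorem of Buskin \cite{Bu} for $n=1$ (see also \cite{Hu}) and of Markman \cite[Theorem 1.1]{Ma1} for all $n$. Isometries have multiplier $1$, the first term of the sequence $4\cos^2(\pi/d)$, $d\geq 3$. We treat the next seven terms.

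\begin{thm}\label{main}
Let $X$ and $Y$ be projective manifolds of $K3^{[n]}$-type and $K3^{[n']}$-type, $n,n'\ge1$. Let $f:H^2(X,\QQ)\to H^2(Y,\QQ)$ be a morphism of Hodge structures whose multiplier is a Galois conjugate of $4\cos^2(\pi/d)$, where $4\le d\le 10$. If $\dim_\QQ T(X)\le r_d$, with $r_d$ as in the following table, then $f$ is algebraic.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
d&4&5&6&7&8&9&10\\ \hline
4\cos^2\frac{\pi}{d}&2&\frac{3+\sqrt5}{2}&3&2+2\cos\frac{2\pi}7&2+\sqrt2&2+2\cos\frac{2\pi}9&\frac{5+\sqrt5}{2}\\
r_d&13&18&9&15&10&9&10\\
m_d&16&12&12&8&8&6&8
\end{array}
\]
\end{thm}

The integers $m_d$ enter the proof, which is completed in Section \ref{sec-proofs}. The bound $r_d$ is $m_d-3$ times the degree of the multiplier over $\QQ$.

Markman's theorem has been extended to certain pairs $n\neq n'$ by O'Grady \cite{OG}, and to isomorphisms of homological motives preserving cup product by Maulik, Shen and Yin \cite{MSY}. Both results concern isometries. Varesco \cite{Va} obtained the multipliers $2$ and $3$ from symplectic automorphisms of $K3$ surfaces. His construction needs $T(X)$ to embed in the invariant part of $H^2$, which is automatic only up to dimension $11$ and $7$ respectively. He also deduced the algebraicity of similitudes from that of the Kuga--Satake correspondence. The latter is known for special families, such as those in \cite{Fl,FF}. Its algebraicity for all $K3$ surfaces, and the Hodge conjecture for their products, were announced in the companion manuscripts \cite{O1,O2}. The first was withdrawn because of a sign error. We treat both statements as open and use neither.

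\subsection{Real multiplication}
If $\End_{Hdg}T(X)$ is totally real, its only isometries are $\pm1$. The theorems of Buskin and Markman then say nothing about its irrational elements.

\begin{cor}\label{cor-RM}
Let $X$ be a projective manifold of $K3^{[n]}$-type. Every Hodge endomorphism of $H^2(X,\QQ)$ is algebraic in each of the following cases.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
\End_{Hdg}T(X)&\QQ(\sqrt5)&\QQ(\cos\frac{2\pi}7)&\QQ(\sqrt2)&\QQ(\sqrt2,\sqrt5)&\QQ(\cos\frac{2\pi}9)&\QQ(\sqrt3)\\ \hline
\dim_\QQ T(X)\le&18&15&12&12&9&8
\end{array}
\]
If moreover $n=1$, then the Hodge conjecture holds for $X\times X$.
\end{cor}

For surfaces and the field $\QQ(\sqrt5)$ this leaves only Picard number $2$. There we need one local condition. We regard $T(S)$ as a quadratic space over the totally real field acting on it, as in Section \ref{sec-forms}.

\begin{thm}\label{thm-sqrt5}
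Let $S$ be a projective $K3$ surface such that $\End_{Hdg}T(S)$ contains $F=\QQ(\sqrt5)$. The elements of $F$ are algebraic, except possibly when $S$ has Picard number $2$ and the $10$-dimensional quadratic $F$-space $T(S)$ has Witt index $3$ at some finite place. Infinitely many $10$-dimensional quadratic $F$-spaces are not exceptional and occur as $T(S)$, each for an $8$-dimensional family of $K3$ surfaces.
\end{thm}

Real multiplication was shown to be algebraic for double planes branched along six lines by Schlickewei \cite{Sc}. The work closest to ours is that of van Geemen and Sch\"utt \cite{GS}. They use Dickson polynomials to deform the union of two graphs of automorphisms. This gives explicit families with algebraic real multiplication, including a $7$-dimensional family for $\QQ(\sqrt5)$ and a $3$-dimensional family for $\QQ(\cos\frac{2\pi}{7})$. The kernels in Section \ref{sec-MF} are categorical versions of their correspondences.

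\subsection{Outline of the proof}
Following \cite{Bu,Ma1}, we deform one object on a special product of $K3$ surfaces. Our object is not the kernel of an equivalence, and we deform it by semiregularity.

\underline{Step 1:} For each $d$ we construct an object $\E\in D^b(S_1\times S_2)$. Its action $\varphi$ on Mukai lattices has the required multiplier $\lambda$, the $\lambda$-eigenspace of $\varphi^\dagger\varphi$ has dimension $m_d$, and $\dim\Ext^2(\E,\E)=46-m_d$. For $d\ne4,6$ it comes from a graded matrix factorization of $x^d-y^d$. These factorizations are the permutation defects of \cite{BR,DRR}. The expectation that such defects persist under certain deformations appears in the physics literature \cite{CR,AGV}.

\underline{Step 2:} We embed $T(X)$ in the whole Mukai lattice of $S_1$, rather than in $H^2(S_1,\QQ)$. The resulting deformations of $D^b(S_i)$ are non-commutative. They become deformations of twisted $K3$ surfaces once $S_1$ and $S_2$ are replaced by suitable twisted Fourier--Mukai partners.

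\underline{Step 3:} Hodge theory shows that the semiregularity map has rank at least $46-m_d$. It is therefore injective, and $\E$ deforms. Arguments of this kind, and the use of projective bundles to remove the twist, appear in Markman's work on Weil classes \cite{Ma2}; a similar dimension count is used in \cite{O1}. The theorems of Buskin and Markman then transport the resulting cycle to $X\times Y$.

\subsection{Why is the rank bounded?}
We do not prove that all Hodge morphisms are algebraic, and we cannot remove the exception in Theorem \ref{thm-sqrt5}. The method has a numerical limit. Our kernels are simple and rigid, so $\tr(\varphi^\dagger\varphi)=\chi(\E,\E)=48-m_d$. The eigenvalues of $\varphi^\dagger\varphi$ are non-negative, whence
\[
m_d\,\bigl(1+\tr_{\QQ(\lambda)/\QQ}\lambda\bigr)\le48 .
\]
Equality holds for $d=4,5,6,7,10$. For these multipliers a larger eigenspace would require kernels of a different nature.

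\section{Quadratic spaces over totally real fields}\label{sec-forms}

Let $F\subset\RR$ be a totally real number field, and let $\iota_0$ be the given embedding. Quadratic spaces are assumed non-degenerate. If $F$ acts by self-adjoint operators on a rational quadratic space $A$, the pairing is the trace of a unique $F$-bilinear pairing. For a real place $\iota$, the space $A_\iota:=A\otimes_{F,\iota}\RR$ is the $\iota$-eigenspace of $A_\RR$.

We say that $A$ has {\em $K3$ signature} if the positive index of $A_\iota$ is $2$ for $\iota=\iota_0$ and $0$ otherwise. This holds for $T(X)$ whenever $F\subset\End_{Hdg}T(X)\subset\CC$. We will use Witt's theorem and the following consequence of the Hasse--Minkowski theorem \cite[63:21, 66:3]{OM}.

\begin{lem}\label{lem-HM}
A quadratic $F$-space $A$ embeds in a quadratic $F$-space $B$ if it does so at every place. If $\dim B-\dim A\ge3$, only the real places need be checked.
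\end{lem}

\begin{lem}\label{lem-common}
Let $H$ be a quadratic $F$-space of dimension $m$ whose positive indices add up to at most $4$. Let $T_0\subset H$ and $A$ be spaces of $K3$ signature with $\dim T_0\le m-4$ and $\dim A\le m-3$. Then $A$ embeds in a subspace $T$ of $K3$ signature with $T_0\subset T\subset H$ and $\dim T\le m-2$. If $\dim T_0\le m-6$, one can take $\dim T=m-3$.
\end{lem}

\begin{proof}
Adding copies of $\langle-1\rangle$, we may assume that $\dim A=m-3$. The negative index of $H$ is at least $m-4$ at $\iota_0$ and at least $m-2$ elsewhere. By Lemma \ref{lem-HM} we may thus assume that $A\subset H$. If $\dim T_0\le m-6$, then $T_0$ embeds in $A$, and an isometry of $H$ moves $A$ to a subspace containing $T_0$.

In general, $A^\perp$ has dimension $3$ and $T_0^\perp$ has dimension at least $4$. At each real place they have the same positive index $p_\iota\le2$. Choose $x_1\in A^\perp$ whose square is positive where $p_\iota\ge1$ and negative elsewhere. Lemma \ref{lem-HM} provides $y_1\in T_0^\perp$ with the same square. Consider the equation
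\[
(x_2,x_2)=(y_2,y_2),\qquad x_2\in A^\perp\cap x_1^\perp,\quad y_2\in T_0^\perp\cap y_1^\perp .
\]
At every real place it has a solution whose common value is positive if $p_\iota=2$ and negative otherwise. It defines a smooth projective quadric in at least five variables. The quadric therefore has an $F$-point and satisfies weak approximation, so there is a solution over $F$ with these signs.

The planes $\langle x_1,x_2\rangle$ and $\langle y_1,y_2\rangle$ are isometric and have positive indices $p_\iota$. After moving $A$ by an isometry of $H$ they coincide. Take $T$ to be their orthogonal complement.
\end{proof}

For $T$ of $K3$ signature, set
\[
\Omega_T:=\{[\omega]\in\PP(T_{\iota_0}\otimes_\RR\CC)\ :\ (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.
\]

\begin{lem}\label{lem-dense}
The group of $F$-linear isometries of $T$ acts on $\Omega_T$ with dense orbits.
\end{lem}

\begin{proof}
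The group $O(T_{\iota_0})$ acts transitively on $\Omega_T$ and is generated by reflections. Each reflection is a limit of reflections in vectors of $T$.
\end{proof}

\section{Deforming a tight kernel}\label{sec-deform}

In Section \ref{sec-tight} we state the criterion for algebraicity on which the paper rests. In Section \ref{sec-tools} we recall the tools for its proof, which is given in Section \ref{sec-criterion}.

\subsection{Tight kernels}\label{sec-tight}
For a projective $K3$ surface $S$, let $\tH(S)$ be $H^*(S,\QQ)$ with the Mukai pairing $((r,c,s),(r',c',s'))=cc'-rs'-r's$. It has signature $(4,20)$ and a weight two Hodge structure with $\tH^{2,0}=H^{2,0}$. An object $\E\in D^b(S_1\times S_2)$ induces a morphism of Hodge structures $\varphi_\E:\tH(S_1)\to\tH(S_2)$ through the class $ch(\E)\sqrt{td}$. Riemann--Roch gives
\begin{equation}\label{eq-RR}
\chi(\E,\E')=\tr(\varphi_\E^\dagger\varphi_{\E'}).
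\end{equation}
Put $\varphi:=\varphi_\E$. Let $\lambda$ be the eigenvalue of $\varphi^\dagger\varphi$ on $H^{2,0}(S_1)$, let $V\subset\tH(S_1)_\RR$ be the $\lambda$-eigenspace, and let $m:=\dim V$.

\begin{defi}
The object $\E$ is a {\em tight kernel of type $(\lambda,m)$} if $\varphi^\dagger\varphi$ is semisimple, $\lambda$ is totally positive, $\Ext^i(\E,\E)=0$ for $i<0$, and
\[
\dim\Ext^2(\E,\E)\le46-m.
\]
\end{defi}

Let $\E$ be tight and put $F:=\QQ(\lambda)\subset\RR$. Let $H\subset\tH(S_1)$ be the kernel of $p(\varphi^\dagger\varphi)$, where $p$ is the minimal polynomial of $\lambda$. With $\lambda$ acting as $\varphi^\dagger\varphi$, it is a quadratic $F$-space of dimension $m$. It contains $T(S_1)$, and $H_{\iota_0}=V$.

\begin{thm}\label{thm-criterion}
Let $T$ be an $F$-subspace of $K3$ signature with $T(S_1)\subset T\subset H$ and $\dim_FT\le m-2$. Assume that each of the rational quadratic spaces $T^\perp\subset\tH(S_1)$ and $\varphi(T)^\perp\subset\tH(S_2)$ contains a non-zero isotropic vector.

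Let $Z$ and $Z'$ be projective $K3$ surfaces and $f:T(Z)\to T(Z')$ a Hodge isomorphism of multiplier $\lambda$. If the quadratic $F$-space $T(Z)$ embeds in $T$, then $f$ is induced by an algebraic cycle.
\end{thm}

The isotropy assumption holds when $\dim_\QQ T\le19$. Indeed, both complements are then indefinite of dimension at least $5$.

\subsection{Twisted sheaves and semiregularity}\label{sec-tools}
Let $\alpha$ be a Brauer class on a projective $K3$ surface $M$, and $G$ a locally free $\alpha$-twisted sheaf. Following \cite[Sec.~3]{Y}, define for $A\in D^b(M,\alpha)$ the algebraic class
\[
ch_G(A):=ch(A\otimes G^\vee)\big/\sqrt{ch(G\otimes G^\vee)}.
\]
For the kernel of a functor $D^b(M_1,\alpha_1)\to D^b(M_2,\alpha_2)$ we use $G_1^\vee\boxtimes G_2$. By Grothendieck--Riemann--Roch, kernels then act functorially on the spaces $\tH(M)$, and equivalences act by Hodge isometries. Tensoring $G$ with an untwisted bundle $G'$ multiplies $ch_G$ by $\exp(-c_1(G')/\rank G')$.

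Let $\pi:P\to M$ be the Severi--Brauer variety of lines in $G$. The functor $A\mapsto\pi^*A\otimes\OO(1)$ embeds $D^b(M,\alpha)$ fully faithfully in the untwisted category $D^b(P)$, and
\begin{equation}\label{eq-SB}
ch(\pi^*A\otimes\OO(1))=\exp(\eta)\,\pi^*ch_G(A),\qquad \eta:=c_1(T_{P/M})/\rank G .
\end{equation}

The {\em semiregularity map} of a perfect complex $\F$ on a smooth projective variety $P$ is
\[
s_\F:\Ext^2(\F,\F)\to\bigoplus_qH^{q+2}(P,\Omega^q_P),\qquad x\mapsto\tr\bigl(x\circ\exp(-at_\F)\bigr),
\]
where $at_\F$ is the Atiyah class. Its image contains $b\cup ch(\F)$ for every $b\in H^2(\OO_P)$. It also contains the contraction of $ch(\F)$ with every $\xi\in H^1(T_P)$, by \cite[Cor.~4.3]{BF}.

\begin{thm}[Buchweitz--Flenner, Pridham]\label{thm-semireg}
Let ${\mathcal P}\to B$ be a smooth proper morphism of algebraic spaces with projective fibers, where $B$ is a smooth complex variety. Let $\F$ be a perfect complex on the fiber over $0\in B$ such that $\Ext^{<0}(\F,\F)=0$ and $s_\F$ is injective. If $ch(\F)$ remains a Hodge class near $0$, then $\F$ extends over an \'etale neighborhood of $0$.
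\end{thm}

The obstructions over Artin rings vanish by \cite[Cor.~2.25]{Pr} and the degeneration of the Hodge spectral sequence. The stack of complexes without negative self-extensions is algebraic \cite{Li}, \cite[Tag 0DLN]{St}. It is thus smooth over $B$ at $\F$, which gives the form stated.

\subsection{Proof of Theorem \ref{thm-criterion}}\label{sec-criterion}
Put $T_1:=T$, $T_2:=\varphi(T)$ and $N_i:=T_i^\perp\subset\tH(S_i)$. Each $T_i$ contains $T(S_i)$, so $N_i$ consists of algebraic classes. Each $T_i$ is non-degenerate of positive index $2$, because $\lambda$ is totally positive. Since $\varphi^\dagger\varphi$ preserves $T$, we have $\varphi(N_1)\subset N_2$ and $\varphi^\dagger(N_2)\subset N_1$.

\medskip
\underline{Step 1:} (Two isotropic vectors)
Let $pr$ be the orthogonal projection onto $V$. The space $V':=V\cap N_{1,\RR}$ has dimension $m-\dim_FT\ge2$. Both maps
\[
pr:N_{1,\RR}\to V',\qquad pr\circ\varphi^\dagger:N_{2,\RR}\to V'
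\]
are surjective, the second because $\varphi^\dagger\varphi V'=V'$. A quadratic space containing a non-zero isotropic vector is spanned by isotropic vectors. We can therefore choose primitive integral isotropic vectors $\beta_i\in N_i$ such that
\begin{equation}\label{eq-indep}
pr(\beta_1)\ \mbox{ and }\ pr(\varphi^\dagger\beta_2)\ \mbox{ are linearly independent.}
\end{equation}

\medskip
\underline{Step 2:} (Twisted partners)
There are a projective $K3$ surface $M_i$ and an equivalence $\Psi_i:D^b(S_i)\to D^b(M_i,\alpha_i)$ taking $\beta_i$ to the class $pt$ of a point. Indeed, tensoring by a line bundle, the spherical twist in $\OO_{S_i}$ and a shift reduce us to the case where $\beta_i$ has positive rank. Then $M_i$ is the moduli space of stable sheaves with Mukai vector $\beta_i$ for a generic polarization \cite{C,Y}.

Let $G_i$ be a locally free $\alpha_i$-twisted sheaf of least positive rank. Its non-zero endomorphisms are generically invertible, so it is simple. We use $\Psi_i$ and $G_i$ to identify $\tH(S_i)$ with $\tH(M_i)$. The space $T_i$ lies in $pt^\perp=H^2\oplus H^4$ and projects isometrically onto a subspace $T_i'$ of $H^2(M_i,\QQ)$.

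Choose a primitive class $h_i\in H^2(M_i,\ZZ)$ in the positive cone, orthogonal to $T_i'$. We may assume that $h_i$ is nef. To see this, note that the spherical twist in a twisted line bundle on a $(-2)$-curve fixes $pt$ and acts on $pt^\perp/pt$ as the reflection in that curve. We compose $\Psi_i$ with a sequence of such twists.

There is $b_i\in T_i'$ with $T_i=\{x+(b_i,x)pt:x\in T_i'\}$. Since $T_i\supset T(M_i)$, the class $b_i$ is algebraic. Choose a stable vector bundle $G_i'$ with $c_1(G_i')/\rank G_i'=b_i$. This is possible because stable bundles of any rank $\geq 2$ and any determinant exist for large $c_2$ \cite{LQ}. Replacing $G_i$ by $G_i\otimes G_i'$, we obtain
\[
T_i\subset H^2(M_i,\QQ),\qquad h_i\perp T_i,\qquad\beta_i=pt .
\]
The Azumaya algebra ${\mathcal E}nd(G_i)$ is the tensor product of the endomorphism algebras of two simple bundles. By Serre duality the trace-free part of each factor has no $H^2$. Hence the Severi--Brauer variety $P_i\to M_i$ of $G_i$ extends along every deformation of $M_i$, \'etale locally on the base.

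Let $\E'$ be the kernel obtained by transporting $\E$ through $\Psi_1$ and $\Psi_2$. Its Mukai vector $v\in H^*(M_1\times M_2,\QQ)$ induces $\varphi$. Let $\pi:P_1\times P_2\to M_1\times M_2$ be the projection, and put $\F:=\pi^*\E'\otimes\OO(-1,1)$. This is an untwisted perfect complex with $\Ext^*(\F,\F)\cong\Ext^*(\E,\E)$. By (\ref{eq-SB}),
\begin{equation}\label{eq-chF}
ch(\F)=\theta\cdot\pi^*v,\qquad\theta:=\exp(\eta_2-\eta_1)\,\pi^*td^{-1/2}.
\end{equation}
The class $\theta$ is invertible and remains algebraic on every deformation of the two projective bundles.

\medskip
\underline{Step 3:} (Semiregularity)
Let $\sigma_1$ span $H^{2,0}(M_1)$ and put $\sigma_2:=\varphi\sigma_1$, so that $(\sigma_2,\bar\sigma_2)=\lambda(\sigma_1,\bar\sigma_1)$. The space $Y_i:=H^{1,1}(M_i)\oplus H^4(M_i,\CC)$ is the orthogonal complement of $\beta_i$ in $\tH^{1,1}(M_i)$. It has dimension $21$. For $y\in Y_i$ define an operator on $\tH(M_i)_\CC$ by
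\[
n_y(x):=(x,\bar\sigma_i)\,y-(x,y)\,\bar\sigma_i .
\]
For $y\in H^{1,1}(M_i)$ these are the contractions with the classes in $H^1(T_{M_i})$, and $n_{pt}$ is cup product with $\bar\sigma_i$. This space of operators is stable under transposition with respect to the Poincar\'e pairing.

Every first order deformation of $M_1\times M_2$ lifts to the projective bundles, and contraction with the lift annihilates $\theta$. By (\ref{eq-chF}), the image of $s_\F$ therefore contains $\theta\cdot\pi^*w$ for every class $w$ inducing one of the homomorphisms
\begin{equation}\label{eq-variation}
n_{y_2}\varphi-\varphi\, n_{y_1},\qquad (y_1,y_2)\in Y_1\oplus Y_2 .
\end{equation}
Suppose that (\ref{eq-variation}) vanishes. Evaluating on $\sigma_1$ gives $\varphi y_1=\lambda y_2$. Evaluating on $\tH^{1,1}(M_1)$ gives $\varphi^\dagger y_2=y_1$. Hence $y_1$ determines $y_2$ and lies in $V_\CC\cap\tH^{1,1}(M_1)$, a non-degenerate space of dimension $m-2$. Moreover,
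\[
(y_1,\beta_1)=0,\qquad(y_1,\varphi^\dagger\beta_2)=\lambda(y_2,\beta_2)=0 .
\]
The two vectors in (\ref{eq-indep}) belong to $V_\CC\cap\tH^{1,1}(M_1)$, so these two conditions on $y_1$ are independent. Thus (\ref{eq-variation}) vanishes on a subspace of dimension at most $m-4$, and
\[
\rank s_\F\ \ge\ 42-(m-4)\ \ge\ \dim\Ext^2(\F,\F).
\]
We conclude that $s_\F$ is injective.

\medskip
\underline{Step 4:} (The family)
Quasi-polarized $K3$ surfaces of a given degree form a smooth Deligne--Mumford stack, whose universal family is a smooth proper algebraic space \cite[Sec.~2]{Mau}. Let $B_i$ be an \'etale chart at $(M_i,h_i)$. Near the base point, the period map identifies $B_i$ with an open subset of the period domain of $h_i^\perp$.

Consider the reduced germ in $B_1\times B_2$ along which $v$ and the classes in $N_1$ and $N_2$ remain Hodge. It consists of the pairs of periods $(\omega,\varphi\omega)$ with $\omega\in\Omega_T$ near $\sigma_1$. Indeed, along the germ the first period lies in $T_\CC$ and is an eigenvector of $\varphi^\dagger\varphi$, with eigenvalue $\lambda$ by continuity. Conversely, for $\omega\in\Omega_T$ the identity $(\varphi x,\varphi\omega)=\lambda(x,\omega)$ shows that $\varphi$ is a morphism of Hodge structures.

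By the algebraicity of Hodge loci \cite{CDK}, this smooth germ is a branch of an algebraic subvariety. Normalizing and shrinking, we obtain a smooth pointed variety $(B,0)$ realizing it. After an \'etale base change, $P_1\times P_2$ extends to a family over $B$. The class $ch(\F)$ remains Hodge by (\ref{eq-chF}), so Theorem \ref{thm-semireg} applies. Hence the parallel transport of $ch(\F)$ is algebraic on all fibers near $0$. Dividing by $\theta$, multiplying by suitable powers of $\eta_1$ and $\eta_2$, and pushing forward, we find that the parallel transport of $v$ is algebraic as well. The first periods of these fibers fill a non-empty open subset $U$ of $\Omega_T$.

\medskip
\underline{Step 5:} (Conclusion)
Let $j:T(Z)\to T$ be an isometric $F$-linear embedding. It takes $H^{2,0}(Z)$ to a point $\omega$ of $\Omega_T$. By Lemma \ref{lem-dense} we may assume that $\omega\in U$. Let $Z_1$ and $Z_2$ be the corresponding deformations of $M_1$ and $M_2$. They are projective, and $\varphi:T(Z_1)\to T(Z_2)$ is algebraic by Step 4. The map $j:T(Z)\to T(Z_1)$ is a Hodge isometry. So is $j':=\varphi jf^{-1}:T(Z')\to T(Z_2)$, because
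\[
(\varphi jx,\varphi jy)=(\varphi^\dagger\varphi\, jx,jy)=(f^\dagger fx,y)=(fx,fy).
\]
Both $j$ and $j'^{-1}$ extend to Hodge isometries of $H^2$ by Witt's theorem, and are thus algebraic by \cite{Bu}. Hence $f=j'^{-1}\varphi j$ is algebraic. \qed

\section{Tight kernels from symplectic automorphisms}

\begin{prop}\label{prop-quotient}
There exist tight kernels of types $(2,16)$ and $(3,12)$ with $\dim_\QQ T(S_1)=2$.
\end{prop}

\begin{proof}
Let $S_1$ be the Fermat quartic, which has Picard number $20$. Let $\Gamma$ be a group of symplectic automorphisms of order $p=2$ or $3$, given by changing the signs of two coordinates or by cyclically permuting three. Each non-trivial element has $k=24/(p+1)$ fixed points, all non-degenerate \cite{Ni}. Let $S_2$ be the minimal resolution of $S_1/\Gamma$. Let $\E$ be the kernel of the induction functor $D^b(S_1)\to D^b_\Gamma(S_1)$ followed by the equivalence $D^b_\Gamma(S_1)\cong D^b(S_2)$ of \cite{BKR}.

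The adjoint of induction is restriction, so $\varphi^\dagger\varphi=\sum_{g\in\Gamma}g^*$. This is $p$ times the projection onto the invariants. Thus $\lambda=p$. The Lefschetz formula gives $m=(24+(p-1)k)/p$, which is $16$ or $12$. By adjunction,
\[
\Ext^*(\E,\E)=\bigoplus_{g\in\Gamma}\Ext^*_{S_1\times S_1}(\OO_\Delta,\OO_{{\rm graph}(g)}).
\]
The summand $g=1$ has dimension $22$ in degree $2$. Every other summand has dimension $k$ and lies in degree $2$. Hence there are no negative extensions, and $\dim\Ext^2(\E,\E)$ is $30$ or $34$, as required.
\end{proof}

\section{Tight kernels from matrix factorizations}\label{sec-MF}

In this section we prove the following.

\begin{prop}\label{prop-MF}
Let $d\in\{5,7,8,9,10\}$, let $\zeta$ be any primitive $d$-th root of unity, and put $\lambda:=2+\zeta+\zeta^{-1}$. There exist a projective $K3$ surface $S$ and a tight kernel on $S\times S$ of type $(\lambda,m_d)$. The dimension of $T(S)$ over $\QQ(\lambda)$ is at most $4$ if $d=7$, and is $2$ otherwise.
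\end{prop}

The kernel is defined in Section \ref{sec-MF-def}. We compute its extensions of low degree in Section \ref{sec-MF-ext} and its action on cohomology in Section \ref{sec-MF-coh}.

\subsection{The kernel}\label{sec-MF-def}
Let $W:=\sum_{i=0}^3x_i^{e_i}$, where $x_i$ has degree $a_i$ and $W$ has degree $D$, as follows.
\[
\begin{array}{c|c|c|c}
d&(e_0,e_1,e_2,e_3)&(a_0,a_1,a_2,a_3)&D\\ \hline
5&(5,5,10,2)&(2,2,1,5)&10\\
7&(7,42,3,2)&(6,1,14,21)&42\\
8&(8,8,4,2)&(1,1,2,4)&8\\
9&(9,18,3,2)&(2,1,6,9)&18\\
10&(10,5,5,2)&(1,2,2,5)&10
\end{array}
\]
In each case $e_0=d$, $\sum a_i=D$, and any three of the weights have greatest common divisor $1$. The surface $W=0$ in $\PP(a_0,\dots,a_3)$ has du Val singularities, and its minimal resolution $S$ is a $K3$ surface.

The surface $S$ is birational to a quotient of the Fermat surface of degree $D$. In the primitive cohomology of the latter, each character of $\mu_D^4$ occurs at most once \cite{Sh}. The pull-back of $T(S)$ lies in the sum of the eigenlines conjugate to the one containing the $2$-form. Hence $\dim_\QQ T(S)\le[\QQ(\mu_D):\QQ]$. This gives the bounds on $T(S)$ in the proposition.

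Let ${\mathcal C}$ be the homotopy category of graded matrix factorizations of $W$. Its grading shift satisfies $(D)=[2]$. Since $\sum a_i=D$, Orlov's theorem \cite{Or} identifies ${\mathcal C}$ with the derived category of the smooth stack $W=0$. The McKay correspondence \cite{BKR,CT} identifies the latter with $D^b(S)$. Both equivalences commute with the diagonal symmetries of $W$, and the dg enhancement is unique \cite{LO}.

By \cite[Secs.~3 and 5]{BFK}, kernels of endofunctors of ${\mathcal C}$ are factorizations of $W(x)-W(y)$, equivariant for the group $\{(s,t)\in(\CC^*)^2:s^D=t^D\}$. The identity functor corresponds to the Koszul factorization of the diagonal, induced from the diagonal subgroup $\CC^*$. By \cite[Sec.~8]{To}, the homotopy category of such factorizations of finite rank is a full triangulated subcategory of $D^b(S\times S)$.

Given a graded factorization $K$ of $W(x)-W(y)$, let $\widehat K\in D^b(S\times S)$ be the induced object. Frobenius reciprocity gives
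\begin{equation}\label{eq-Frob}
\Ext^j(\widehat K,\widehat K')=\bigoplus_{\gamma\in\mu_D}\Hom(K,\gamma^*K'[j]),
\end{equation}
where $\gamma$ fixes the $x_i$ and multiplies $y_i$ by $\gamma^{a_i}$.

Let $x,y$ be two variables of degree $a$. For $I\subset\mu_e$ put $p_I:=\prod_{\epsilon\in I}(x-\epsilon y)$. Let $L_I$ be the graded factorization $x^e-y^e=p_I\cdot p_{I^c}$ whose cokernel is $\CC[x,y]/(p_I)$, generated in degree $0$. For $I\subset\mu_d$ put
\[
K_I:=L_I\otimes L_{\{1\}}\otimes L_{\{1\}}\otimes L_{\{1\}},
\]
where the factor with index $i=0,\dots,3$ is in the variables $x_i,y_i$. Then $\widehat K_{\{1\}}=\OO_\Delta$. More generally, $\widehat K_{\{\epsilon\}}$ is the graph of the automorphism $x_0\mapsto\epsilon^{\pm1}x_0$, with a sign fixed by conventions. Our kernel is
\[
\E:=\widehat K_{\{1,\zeta\}}.
\]

\subsection{Extensions of low degree}\label{sec-MF-ext}
Morphisms from $L_I$ to $L_J$ are computed by the periodic complex with terms $\CC[x,y]/(p_J)$ and differentials $p_I$ and $p_{I^c}$. This gives
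\begin{align*}
\textstyle\bigoplus_k\Hom(L_I,L_J(ka))&\cong\CC[x,y]/(p_{I\cap J},\,p_{(I\cup J)^c}),&&\mbox{generated at }k=|J\setminus I|,\\
\textstyle\bigoplus_k\Hom(L_I,L_J[1](ka))&\cong\CC[x,y]/(p_{I\setminus J},\,p_{J\setminus I}),&&\mbox{generated at }k=-|I\setminus J|.
\end{align*}
We call these morphisms {\em even} and {\em odd} respectively, and call $k$ the {\em exponent}. We need the following cases, with $J=\epsilon I$.
\begin{enumerate}
\item[(a)] $I=\{1\}$. If $\epsilon=1$, there is a basis of even elements with exponents $0,\dots,e-2$. Otherwise there is a single basis element, odd of exponent $-1$.
\item[(b)] $I=\{1,\zeta\}$. If $\epsilon=1$, all elements are even, with $k\ge0$, and the identity spans the part with $k=0$. If $\epsilon=\zeta^{\pm1}$, even elements have $k\ge1$ and odd elements have $k=-1$. Otherwise all elements are odd, with $k\in\{-2,-1,0\}$.
\end{enumerate}

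\begin{lem}\label{lem-rigid}
$\Hom(\E,\E)=\CC$, and $\Ext^j(\E,\E)=0$ for $j<0$ and for $j=1$.
\end{lem}

\begin{proof}
By (\ref{eq-Frob}) and the K\"unneth formula, $\Ext^*(\E,\E)$ has a basis consisting of tuples $(\gamma;b_0,\dots,b_3)$. Here $b_0$ is a basis element as in (b), and $b_1,b_2,b_3$ are as in (a), with $\epsilon=\gamma^{a_i}$ for $b_i$. The exponents must satisfy $s:=\sum k_i/e_i\in\ZZ$. If $\nu$ of the $b_i$ are odd, the tuple has degree $j=\nu+2s$.

The element $b_i$ contributes $2k_i/e_i$ to $j$ if it is even, and $1+2k_i/e_i$ if it is odd. Since $d\ge5$, every contribution is non-negative. It vanishes only if $b_i$ is the identity, or if $b_i$ is odd and $e_i=2$. Only one $e_i$ equals $2$, and $j\equiv\nu$ modulo $2$. Thus $j\ge0$, with equality only for the identity of $\E$.

Suppose that $j=1$. As $s\ge-1-1/d$, we have $(\nu,s)=(1,0)$ or $(3,-1)$.

Assume that $(\nu,s)=(1,0)$. If $b_0$ is the odd element, then $\gamma^{a_i}=1$ for $i=1,2,3$. So $\gamma=1$, contradicting (b). After renumbering we may therefore assume that $b_1$ is the odd element. Since $\prod\gamma^{a_i}=1$, we have $\gamma^{a_0}=\gamma^{-a_1}\ne1$. By (b), $\gamma^{a_0}=\zeta^{\pm1}$ and $k_0\ge1$. Then $\gamma^{a_1}\in\mu_{e_1}$ has order $d$, so $d$ divides $e_1$. The inequality $0=s\ge1/d-1/e_1$ forces $e_1=d$, and so $a_1=a_0$. Hence $\zeta^2=1$, a contradiction.

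Assume that $(\nu,s)=(3,-1)$. Then $\sum(k_i+1)/e_i=0$, and an odd $b_i$ with $i\ge1$ contributes zero to this sum. So the even element is not $b_0$; say it is $b_3$. We get
\[
(k_0+1)a_0+(k_3+1)a_3=0 .
\]
Thus $k_0=-2$ and $a_3$ divides $a_0$. As $\gamma^{a_3}=1$, also $\gamma^{a_0}=1$. By (b), $b_0$ is even, a contradiction.
\end{proof}

\subsection{The action on cohomology}\label{sec-MF-coh}
Let $g$ and $\tau$ be the isometries of $\tH(S)$ induced by $\widehat K_{\{\zeta\}}$ and by the grading shift $(-a_0)$. They commute, preserve the integral lattice and the Hodge structure, and satisfy $g^d=\tau^d=1$. Put $u:=g\tau$.

For disjoint $I$ and $J$, multiplication by $p_I$ yields an exact triangle
\[
K_J(-|I|a_0)\to K_{I\cup J}\to K_I .
\]
Filtering $K_{\{1,\zeta\}}$ in both possible ways, and filtering the zero object $K_{\mu_d}$, we obtain
\begin{equation}\label{eq-relations}
\varphi=1+u=g+\tau,\qquad1+u+\dots+u^{d-1}=0 .
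\end{equation}
In particular $(1-g)(1-\tau)=0$. The residue formula for the $2$-form shows that $g$ acts on $H^{2,0}(S)$ by $\zeta^{\pm1}$. Hence $\tau$ acts trivially there. The operator
\[
\varphi^\dagger\varphi=2+u+u^{-1}
\]
is thus semisimple, with eigenvalue $\lambda$ on $H^{2,0}(S)$. Its $\lambda$-eigenspace has dimension $m=2\ell$, where $\ell$ is the multiplicity of $\zeta$ as an eigenvalue of $u$.

\begin{lem}\label{lem-trace}
$\ell=-\tr u=m_d/2$.
\end{lem}

\begin{proof}
If $d$ is prime, (\ref{eq-relations}) makes $\tH(S)$ a vector space over $\QQ(\zeta)$. So $\ell=-\tr u=24/(d-1)$. This settles $d=5,7$.

In general, $\tr u^k$ is the Euler pairing of $\OO_\Delta$ with the object induced by $K_{\{\zeta^k\}}(-ka_0)$, by (\ref{eq-RR}). Apply (\ref{eq-Frob}) and (a), with $\epsilon_0=\zeta^k\gamma^{a_0}$ and $\epsilon_i=\gamma^{a_i}$ for $i\geq 1$. We must count, with sign $(-1)^\nu$, the tuples for which $D$ divides $ka_0+\sum k_ia_i$. We impose this divisibility by averaging over $t\in\mu_D$.

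The signed sum of $t^{k_ia_i}$ over the basis in (a) is $t^{-a_i}(e_i\delta_i-1)$. Here $\delta_i=1$ if $\epsilon_i=t^{a_i}=1$, and $\delta_i=0$ otherwise. Since $\prod t^{-a_i}=1$, we get
\begin{align*}
\tr u^k&=\frac1D\sum_{\gamma,t\in\mu_D}t^{ka_0}\prod_{i=0}^3(e_i\delta_i-1)\\
&=\frac1D\sum_{J\subset\{1,2,3\}}\ \prod_{i\in J}(-e_i)\cdot\Bigl(h_J^2\,\bigl[\,h_J\mid ka_0\bigr]-d\,c_J^2\,\bigl[\,d\mid kh_J/c_J\bigr]\Bigr).
\end{align*}
Here $h_J$ is the greatest common divisor of $D$ and the $a_i$, $i\in J$, and $c_J:=\gcd(h_J,a_0)$. A square bracket is $1$ or $0$ according as the divisibility holds or not. Substituting the weights, we obtain the traces below. They determine $\ell$, because $u$ is rational.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l}
d&\mbox{traces}&\ell\\ \hline
8&\tr u=-4,\ \tr u^4=-8&(24-\tr u^4)/8=4\\
9&\tr u=\tr u^3=-3&(24-\tr u^3)/9=3\\
10&\tr u=-4,\ \tr u^2=4,\ \tr u^5=-24&(24-\tr u^5-\tr u^2+\tr u)/10=4
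\end{array}
\]
In each case $\ell=-\tr u=m_d/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-MF}]
Lemma \ref{lem-rigid} and Serre duality on $S\times S$ give $\chi(\E,\E)=2+\dim\Ext^2(\E,\E)$. By (\ref{eq-RR}) and Lemma \ref{lem-trace},
\[
\dim\Ext^2(\E,\E)=\tr(2+u+u^{-1})-2=46-m_d .
\]
We have $m=m_d$, and $\lambda$ is totally positive. Hence $\E$ is tight.
\end{proof}

\section{Algebraicity of the Hodge morphisms}\label{sec-proofs}

We first use Markman's theorem to pass to surfaces, and then prove the results stated in the introduction.

\begin{lem}\label{lem-surface}
Let $X$ be a projective manifold of $K3^{[n]}$-type with $\dim T(X)\le19$. There exist a projective $K3$ surface $Z$ and a Hodge isometry $T(Z)\to T(X)$ which, together with its inverse, is induced by an algebraic cycle.
\end{lem}

\begin{proof}
Assume that $n\ge2$. The rational N\'eron--Severi space of $X$ is indefinite of dimension at least $4$. By Lemma \ref{lem-HM} it contains a class $\delta$ of square $2-2n$. By Witt cancellation, $\delta^\perp\subset H^2(X,\QQ)$ is isometric to the rational $K3$ lattice. The surjectivity of the period map yields a $K3$ surface $Z$ with a Hodge isometry $H^2(Z,\QQ)\cong\delta^\perp$. It is projective, since $\delta^\perp$ contains a Hodge class of positive square.

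We obtain a Hodge isometry $H^2(Z^{[n]},\QQ)\cong H^2(X,\QQ)$. Both it and its inverse are algebraic, by \cite[Theorem 1.1]{Ma1}. The natural isometry $T(Z)\to T(Z^{[n]})$ is induced by the universal subscheme. Its inverse is pull-back along the rational map $z\mapsto\{z,z_2,\dots,z_n\}$, for fixed distinct points $z_2,\dots,z_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\lambda:=\lambda(f)$ and $F:=\QQ(\lambda)$. Since $\lambda\neq0$, the map $f$ restricts to an isomorphism $T(X)\to T(Y)$. A Hodge morphism vanishing on $T(X)$ is induced by a combination of products of curves in $X$ and divisors in $Y$, by the Lefschetz theorems. It therefore suffices to realize this restriction by a cycle. By Lemma \ref{lem-surface} we may assume that $X$ and $Y$ are $K3$ surfaces.

The quadratic $F$-space $T(X)$ has $K3$ signature and dimension at most $m_d-3$. Propositions \ref{prop-quotient} and \ref{prop-MF} provide a tight kernel of type $(\lambda,m_d)$ with $\dim_FT(S_1)\le m_d-4$. Apply Lemma \ref{lem-common} to $T_0=T(S_1)$ and $A=T(X)$. We get a subspace $T$ of $K3$ signature in which $T(X)$ embeds, with $T(S_1)\subset T\subset H$ and $\dim_FT\le m_d-2$.

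For $d=5$ we have $\dim_FT(S_1)=2$, and we take $\dim_FT=9$. Then $\dim_\QQ T\le18$ for every $d$. The isotropy assumption of Theorem \ref{thm-criterion} thus holds, and that theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-RM}]
Each of the fields is generated by one or two of the numbers $2\cos(\pi/d)$, with $d\in\{4,5,6,7,9\}$ and $\dim T(X)\le r_d$. Such a generator has multiplier $4\cos^2(\pi/d)$. It is therefore algebraic by Theorem \ref{main}, and algebraic endomorphisms form a $\QQ$-algebra.

For a $K3$ surface $X$, the Hodge classes of $H^4(X\times X,\QQ)$ are spanned by the Hodge endomorphisms of $H^2(X,\QQ)$ and the two fiber classes. The other degrees are covered by the Lefschetz theorems.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sqrt5}]
By Theorem \ref{main} we may assume that $\dim_FT(S)=10$. Let $f:=(1+\sqrt5)/2\in F$. Take the tight kernel of type $(f^2,12)$ in Proposition \ref{prop-MF}, and denote its surface by $S_1$. Then $H=\tH(S_1)$.

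We claim that the quadratic $F$-space $H$ is hyperbolic at every finite place. The isometry $u$ makes $H$ a hermitian space of dimension $6$ over $K=\QQ(\mu_5)$, whose trace form is the Mukai pairing. It suffices to show that $-\Delta$ is a local norm from $K$ at every finite place of $F$, where $\Delta$ is the hermitian determinant.

The integral Mukai lattice is unimodular and $u$-invariant. So away from $5$ the determinant is a unit up to norms. As $K/F$ is unramified there, $-\Delta$ is a norm. The positive indices of the hermitian form at the two real places add up to $2$, so $\Delta$ has the same sign at both. Hilbert reciprocity now gives the assertion at the unique place over $5$. This proves the claim.

The Witt index of $T(S)$ at a finite place is at least $3$. If $S$ is not exceptional, it is always at least $4$. Then $T(S)$ embeds in the $12$-dimensional hyperbolic space at every finite place. It also embeds in $H$ at the real places, where the negative indices of $H$ are at least $8$ at $\iota_0$ and at least $10$ at the other place. By Lemma \ref{lem-HM}, $T(S)$ is isometric to a subspace $T$ of $H$. The plane $T(S_1)$ embeds in $T$ by the same lemma, so we may assume that $T\supset T(S_1)$.

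Over $\QQ$, the space $T^\perp$ is isometric to the complement of $T(S)$ in $\tH(S)$, and is therefore isotropic. The map $\varphi f^{-1}$ is an isometry of $\tH(S_1)$ taking $T$ to $\varphi(T)$. Hence $\varphi(T)^\perp$ is isotropic too. Theorem \ref{thm-criterion} shows that $f$ is algebraic, and $f$ generates $F$.

It remains to exhibit the families. The positive indices of the quadratic space $H$ are even, so they are $(4,0)$ or $(2,2)$, with $\iota_0$ listed first. Put $c:=\sqrt5$ in the first case and $c:=-\sqrt5$ in the second. For each positive integer $k$, the plane $\langle c,kc\rangle$ embeds in $H$. Its orthogonal complement $A_k$ has $K3$ signature, and has Witt index at least $4$ at every finite place.

Since $c$ has trace zero, the plane is isotropic over $\QQ$. So $A_k$ embeds in the rational $K3$ lattice. By the surjectivity of the period map, the points of the $8$-dimensional domain $\Omega_{A_k}$ are periods of projective $K3$ surfaces. The very general one has transcendental space $A_k$ and endomorphism field $F$ \cite[Lemma 3.2]{vG}. Finally, the discriminants of the $A_k$ take infinitely many values in $F^\times/F^{\times2}$.
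\end{proof}

\end{document}
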